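\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Generalized square knots and slice disks with no ribbon substitute}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A slice disk determines a metabolizer for its boundary knot, and it determines which representations of the knot group extend over its exterior. We show that the Slice-Ribbon Conjecture becomes false once either kind of data has to be preserved. For the generalized square knot $Q_{p,q}=T_{p,q}\#T_{-p,q}$, every rational metabolizer is realized by a smooth disk in the standard 4--ball. If $(p,q)\neq(3,2),(5,2)$, infinitely many of them are realized by no ribbon disk. For each $r$, a sum of square knots has a finite quotient group that extends over a slice disk, but only over disks with at least $r$ local maxima.

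The disks are fibered and are indexed by 2--string links. We use circle actions to show that their ambient homotopy 4--balls are all standard. For rational tangles, these are the Casson-Gordon balls of Meier and Zupan. We also obtain a slice disk for the square knot whose exterior has $\pi_1$--injective boundary.
\end{abstract}

\maketitle

\section{Introduction}

The Slice-Ribbon Conjecture of Fox~\cite{Fox62} predicts that a knot bounding a smooth disk in $B^4$ also bounds a \emph{ribbon} disk, one on which the radial function has no local maxima. The conjecture has to be stated for knots and not for disks, since a ribbon disk can be spoiled by a connected sum with a suitable knotted 2--sphere. That operation is invisible from the boundary, however. For example, it does not change the \emph{metabolizer} of a disk $D$, which is the kernel of the map from the rational Alexander module of the knot to that of $D$. The metabolizer is the input for metabelian obstructions to sliceness, and it is a basic tool for telling disks apart~\cite{MP19}.

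It is therefore natural to ask whether every slice disk can be traded for a ribbon disk with the same metabolizer. We show that the answer is no. Following Meier and Zupan~\cite{MZ22}, we call $Q_{p,q}=T_{p,q}\#T_{-p,q}$ a \emph{generalized square knot}, where $p>q\geq2$ are coprime.

\begin{theorem}\label{thm:main}
Let $Q=Q_{p,q}$ be a generalized square knot.
\begin{enumerate}
\item Every metabolizer of the rational Blanchfield form of $Q$ is the metabolizer of a smooth slice disk for $Q$ in the standard 4--ball.
\item If $(p,q)\neq(3,2),(5,2)$, then infinitely many of these metabolizers belong to no ribbon disk for $Q$, and to no homotopy-ribbon disk in any homotopy 4--ball.
\end{enumerate}
\end{theorem}

Here a disk is \emph{homotopy-ribbon} if the knot group surjects onto the fundamental group of the disk exterior. Ribbon disks have this property. Part (1) is a complete list of the metabolizers of slice disks for $Q$. The obstruction in part (2) comes down to the existence of a necklace with $p$ beads and $q$ colors that differs from its mirror image, and this explains the two excluded pairs.

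The same failure occurs for finite quotients of the knot group, where it can be made arbitrarily large. A \emph{coloring} of a knot is a surjection from its group to a finite group. It \emph{extends over} a slice disk if it factors through the group of the disk exterior.

\begin{theorem}\label{thm:color}
Let $Q$ be any generalized square knot, and let $r\geq1$. The $r$--fold connected sum $\#^rQ$ has a coloring $\rho$ by a metabelian group such that
\begin{enumerate}
\item $\rho$ extends over a smooth slice disk in $B^4$;
\item every slice disk in $B^4$ over which $\rho$ extends has at least $r$ local maxima; and
\item $\rho$ extends over no homotopy-ribbon disk in any homotopy 4--ball.
\end{enumerate}
\end{theorem}

For the square knot and $r=1$, the group can be taken to be $(\Z/7)^2\rtimes\Z/6$. Thus there are colored knots that are slice but not ribbon. We know of no earlier example of the phenomenon in either theorem.

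Homotopy-ribbon disks for fibered knots are quite rigid. Casson and Gordon~\cite{CG83} proved that such a disk forces the closed monodromy to extend over a handlebody. Meier and Zupan~\cite{MZ22} classified these extensions for $Q_{p,q}$, and Agol and Ren~\cite{AR26} recently gave an algorithm that finds all minimal compressions of an arbitrary monodromy, up to symmetry. The theorem of Casson and Gordon rests on a version of the Loop Theorem. For general slice disks, there need not be any loop to compress.

\begin{theorem}\label{thm:inj}
Every generalized square knot bounds a smooth disk in $B^4$ whose exterior has $\pi_1$--injective boundary.
\end{theorem}

The handlebodies found by Meier and Zupan are branched covers of rational tangles. Each gives a fibered disk in a homotopy 4--ball, and the main work of~\cite{MZ22} is to prove that these balls are standard. In Section~\ref{sec:std}, we replace the rational tangle with an arbitrary 2--string link $\sigma$ and obtain a fibered disk $D_\sigma$ for $Q$ in a 4--manifold $B_\sigma$. All of the results above depend on the following.

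\begin{theorem}\label{thm:std}
For every 2--string link $\sigma$, the manifold $B_\sigma$ is diffeomorphic to $B^4$.
\end{theorem}

The proof exhibits a circle action on the associated homotopy 4--sphere and appeals to Fintushel and Pao~\cite{Fin76,Pao78}. Circle actions were used in a similar spirit by Plotnick~\cite{Plo84} to build fibered 2--knots.

Several other ingredients have antecedents. The way we prescribe equivariant linking numbers is due to Levine~\cite{Lev65}. The isometry induced by a string link is a specialization of its Gassner representation~\cite{KLW01}. Separating two reciprocal eigenvalues over a finite field is an idea used by Kirk and Livingston~\cite{KL99}. The role of torsion in the Alexander module of a disk, as a difference between slice and ribbon obstructions, is discussed by Friedl~\cite{Fri04}.

These results stop short of the conjectures that motivate them. Each $Q_{p,q}$ is a ribbon knot, so they do not disprove Fox's conjecture in its original form. They also do not decide the Generalized Property R Conjecture for the links of~\cite{MZ22}; see~\cite{DPY26,Dia26} for recent work on that problem.

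\subsection*{Organization}
Section~\ref{sec:prelim} collects background on metabolizers and on the fiber of $Q$. In Section~\ref{sec:std}, we construct the disks and prove Theorems~\ref{thm:std} and~\ref{thm:inj}. In Section~\ref{sec:surgery}, we produce string links with prescribed Alexander modules. Theorem~\ref{thm:main} is proved in Section~\ref{sec:met}, and Theorem~\ref{thm:color} in Section~\ref{sec:color}.

\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth and oriented, $I=[0,1]$, and $\Lambda=\Z[t^{\pm1}]$. A bar denotes the involution $t\mapsto t^{-1}$. We write $X\times_tS^1$ for the mapping torus of a diffeomorphism $t$ of $X$.

\subsection{Slice disks and metabolizers}

Let $J$ be a knot that bounds a disk $D$ in a homotopy 4--ball. Denote the exteriors by $E_J$ and $E_D$, so that $\partial E_D$ is the 0--surgery on $J$. The Alexander modules $A(J)$ and $A(D)$ are the first homology groups of the infinite cyclic covers of $E_J$ and $E_D$. For a field $k$, we write $A(\,\cdot\,;k)=A(\,\cdot\,)\otimes_\Z k$.

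By Milnor duality~\cite{Mil68}, $A(J;k)$ carries a nonsingular, skew-symmetric, $t$--invariant form. If $J$ is fibered, this is the intersection form of the closed fiber. A \emph{metabolizer} is a $t$--invariant subspace equal to its orthogonal complement. For $k=\Q$, these are the same as the metabolizers of the Blanchfield form. The infinite cyclic cover of $E_D$ satisfies the duality of a 3--manifold with boundary, which gives the following standard fact.

\begin{lemma}[\cite{Mil68}]\label{lem:half}
For every field $k$, the kernel $P(D;k)$ of $A(J;k)\to A(D;k)$ is a metabolizer.
\end{lemma}

We abbreviate $P(D;\Q)$ to $P(D)$.

\subsection{The fiber of a generalized square knot}

Fix $p$ and $q$, and put $n=pq$, $K=T_{p,q}$, and $Q=Q_{p,q}$. The circle acts on $B^4\subset\mathbb C^2$ by
\begin{equation}\label{eq:action}
\lambda\cdot(z_1,z_2)=(\lambda^pz_1,\lambda^qz_2),
\end{equation}
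and $K$ is a regular orbit in $S^3$. Let $\nu(K)$ be a closed invariant neighborhood of $K$.

The fiber surface $F\subset E_K$ is transverse to the orbits. Its first return map $t$ generates a cyclic group $C$ of order $n$, and $E_K=F\times_tS^1$. The quotient $\D=F/C$ is a disk with two branch points $x_p$ and $x_q$, whose preimages have stabilizers of orders $p$ and $q$.

Let $\Delta$ be the Alexander polynomial of $K$, normalized so that $\bar\Delta=\Delta$ and $\Delta(1)=1$. Up to a power of $t$, it equals
\[
\frac{(t^n-1)(t-1)}{(t^p-1)(t^q-1)}.
\]
The module $H=H_1(F)=A(K)$ is free of rank one over
\[
R=\Lambda/(\Delta)=\Z[C]/(\Delta).
\]
Fix a generator $e$. The ring $R_\Q=R\otimes\Q$ is a product of cyclotomic fields, each preserved by the involution. We regard it as a direct factor of $\Q[C]$, namely the annihilator of $\Delta$.

For $u,v\in H$, let $u\cdot v$ be the intersection number, and set
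\[
\langle u,v\rangle=\sum_{g\in C}(u\cdot gv)\,g\in\Z[C],\qquad \delta=\langle e,e\rangle .
\]
This pairing is linear in $u$ and conjugate-linear in $v$, and $\bar\delta=-\delta$. Since $\Delta\delta=0$, we have $\delta\in R_\Q$.

\begin{lemma}\label{lem:delta}
Let $k$ be a field whose characteristic does not divide $n$, and let $\omega\in k$ be a root of $\Delta$. Then $\delta(\omega)\neq0$. In particular, $\delta$ is a unit of $R_\Q$.
\end{lemma}

\begin{proof}
Put $v=\sum_{j=0}^{n-1}\omega^jt^je\in H\otimes k$. This is $n$ times the component of $e$ in the $\omega^{-1}$--eigenspace. It is nonzero, because $e$ generates $H$ and $\Delta(\omega^{-1})=0$. For every $i$, we have $(t^ie)\cdot v=\omega^i(e\cdot v)=\omega^i\delta(\omega)$. The intersection form is unimodular, so these numbers do not all vanish.
\end{proof}

The product disk for $Q$ has exterior $E_K\times I$, so the closed fiber of $Q$ is $\wh F=\partial(F\times I)$, with monodromy $t$. Let $i_0$ and $i_1$ be the inclusions of $F$ as the bottom and the top of $\wh F$. We identify
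\[
R\oplus R\cong H_1(\wh F)=A(Q),\qquad (u,v)\mapsto i_0(ue)-i_1(ve).
\]
The intersection form of $\wh F$ is then the difference of the forms on the two summands.

\begin{lemma}\label{lem:graphs}
The metabolizers of $A(Q;\Q)$ are exactly the subspaces
\[
P_\gamma=\{(\gamma v,v):v\in R_\Q\},\qquad \gamma\in R_\Q,\quad\gamma\bar\gamma=1.
\]
\end{lemma}

\begin{proof}
The space $R_\Q\oplus R_\Q$ is the orthogonal sum of the nonsingular subspaces $k\oplus k$, where $k$ runs over the fields in $R_\Q$. A metabolizer meets each of these in a $k$--line. This line is not a coordinate axis, since the axes are nonsingular. Hence a metabolizer is the graph of some $\gamma\in R_\Q$. Such a graph is isotropic if and only if $\gamma\bar\gamma\delta=\delta$.
\end{proof}

\subsection{Homotopy-ribbon disks}

We need two results about handlebody extensions. The first is what the proof of~\cite[Theorem~5.1]{CG83} establishes; see also~\cite[Section~2]{AR26}.

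\begin{theorem}[Casson-Gordon]\label{thm:CG}
Let $J$ be a fibered knot with closed fiber $\wh F$, and let $D$ be a homotopy-ribbon disk for $J$ in a homotopy 4--ball. Then the closed monodromy extends over a handlebody $U$ such that $\pi_1(\wh F)\to\pi_1(U)$ factors through the map from $\pi_1(\wh F)$ to the fundamental group of the infinite cyclic cover of $E_D$.
\end{theorem}

In this situation, $P(D)$ lies in the kernel of $H_1(\wh F;\Q)\to H_1(U;\Q)$. Both subspaces have half the dimension of $H_1(\wh F;\Q)$, so they are equal.

\begin{theorem}[{Meier-Zupan~\cite[Theorem~1.7 and Lemma~8.1]{MZ22}}]\label{thm:MZ}
Let $U$ be a handlebody over which the closed monodromy of $Q$ extends. Then the branched covering $\wh F\to\wh F/C$ extends to a $C$--covering of a 3--ball by $U$. It is branched along a rational tangle, each strand of which joins two branch points of the same order.
\end{theorem}

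\section{Standardizing the homotopy 4--balls of string links}\label{sec:std}

A \emph{string link} is a pair $\sigma=\sigma_p\cup\sigma_q$ of disjoint, properly embedded arcs in $\D\times I$, where $\sigma_p$ joins $(x_p,0)$ to $(x_p,1)$ and $\sigma_q$ joins $(x_q,0)$ to $(x_q,1)$. Let $\sigma_0$ denote the vertical string link.

The first homology of the complement of $\sigma$ is freely generated by the two meridians, which can be taken in $\D\times\{0\}$. Hence $F\times\{0\}\to\D\times\{0\}$ extends uniquely to a $C$--covering
\[
N_\sigma\to\D\times I
\]
branched along $\sigma$. Over the boundary sphere, this covering does not depend on $\sigma$. We may therefore identify $\partial N_\sigma$ equivariantly with $\wh F$, by the identity on the bottom. The handlebodies in Theorem~\ref{thm:MZ} are of the form $N_\sigma$ with $\sigma$ rational.

The mapping torus $Z_\sigma=N_\sigma\times_tS^1$ has the same boundary as $E_K\times I$. Gluing along $\partial E_K\times I$, we form
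\[
W_\sigma=Z_\sigma\cup(\nu(K)\times I).
\]
This is a cobordism from $S^3$ to $S^3$ that contains the annulus $K\times I$. Choose $x\in K$, and remove a small open neighborhood of the arc $\{x\}\times I$ from the pair $(W_\sigma,K\times I)$. Call the result $(B_\sigma,D_\sigma)$.

The boundary of this pair does not depend on $\sigma$, and it is $(S^3,Q)$. The exterior of $D_\sigma$ is $Z_\sigma$, so $D_\sigma$ is a fibered disk with fiber $N_\sigma$.

We use the following theorem; see also~\cite{GW14} for a discussion in the smooth category.

\begin{theorem}[Fintushel, Pao~\cite{Fin76,Fin78,Pao78}]\label{thm:Pao}
A homotopy 4--sphere that admits a smooth, effective circle action with orbit space $S^3$ is diffeomorphic to $S^4$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:std}]
Since $t$ has order $n$ on $N_\sigma$, the suspension flow on $Z_\sigma$ is periodic and defines an effective circle action. Near $\partial Z_\sigma$, it agrees with the product action on $E_K\times I$. It therefore extends over $\nu(K)\times I$, and the resulting action on $W_\sigma$ restricts to~\eqref{eq:action} on both boundary components. The orbit space is $S^2\times I$, and the exceptional orbits lie over $\sigma$.

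Cap off both ends with copies of $B^4$ carrying the action~\eqref{eq:action}. We obtain a closed 4--manifold $\Sigma$ with a smooth circle action and orbit space $S^3$. There are two fixed points. The non-free orbits lie over a knot $\kappa\subset S^3$, formed from $\sigma$ and the cones on its endpoints.

The union $\Sigma^*$ of the free orbits is a principal circle bundle over $S^3-\kappa$. Thus $\pi_1(\Sigma^*)$ is normally generated by an orbit and a lift of a meridian of $\kappa$. Both loops can be taken inside one of the caps, so they are null-homotopic in $\Sigma$. The complement of $\Sigma^*$ has codimension two, so $\pi_1(\Sigma^*)\to\pi_1(\Sigma)$ is onto, and $\Sigma$ is simply connected. Moreover, $\chi(\Sigma)=2$, the number of fixed points. Hence $\Sigma$ is a homotopy 4--sphere, and $\Sigma\cong S^4$ by Theorem~\ref{thm:Pao}.

The two caps and the neighborhood of $\{x\}\times I$ together form a smooth 4--ball in $\Sigma$, with complement $B_\sigma$. By the disk theorem, $B_\sigma\cong B^4$.
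\end{proof}

Every diffeomorphism of $S^3$ extends over $B^4$~\cite{Cer68}, so we may choose $B_\sigma\cong B^4$ to be the given identification on the boundary. From now on, $D_\sigma$ is a slice disk for $Q$ in $B^4$. Its Alexander module is
\[
A(D_\sigma)=H_1(N_\sigma),
\]
and the map from $A(Q)$ is induced by the inclusion $\wh F\subset N_\sigma$.

\begin{remark}
For rational $\sigma$, the pairs $(B_\sigma,D_\sigma)$ are the pairs $(B_{c/d},R_{c/d})$ of~\cite{MZ22}. Theorem~\ref{thm:std} thus gives a second proof that those balls are standard. It does not recover the bound in~\cite{MZ22} on the number of canceling handle pairs that are needed.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Choose $\sigma$ so that no properly embedded disk separates its strands. Any prime tangle in the sense of Lickorish~\cite{Lic81} will do, after it is positioned as a string link. Both $\partial Z_\sigma$ and $Z_\sigma$ are mapping tori, so it suffices to show that $\pi_1(\wh F)\to\pi_1(N_\sigma)$ is injective.

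Suppose not. By the Equivariant Loop Theorem~\cite{MY81}, there is a compressing disk for $\wh F$ that is equal to or disjoint from each of its translates. If some element of $C$ exchanges the two sides of this disk, replace it with a parallel copy. Its stabilizer then acts on it by rotations. Its image is therefore a properly embedded disk $G\subset\D\times I$ that meets $\sigma$ transversely in at most one point.

The curve $\partial G$ lifts to an essential curve in $\wh F$, so it has two branch points on each side. It follows that $|G\cap\sigma|$ is even, and hence zero. Then $G$ separates the strands, a contradiction.
\end{proof}

\section{Surgery on the trivial string link}\label{sec:surgery}

In this section, we prove the realization result on which Theorems~\ref{thm:main} and~\ref{thm:color} are based.

\begin{proposition}\label{prop:real}
Suppose that $y,f\in\Z[C]$ satisfy $f-\bar f=y\bar y\delta$. Then there is a string link $\sigma$ and an isomorphism
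\[
A(D_\sigma)\otimes_\Lambda R\;\cong\;\frac{Re\oplus Rm}{R\,(ye+fm)}
\]
under which the map from $A(Q)=R\oplus R$ is
\[
(u,v)\longmapsto (u-v)\,e-v\bar y\delta\, m .
\]
\end{proposition}

The string link will come from surgery on a single unknot in the complement of $\sigma_0$.

\subsection{Equivariant linking numbers}

Let $a$ and $b$ be disjoint 1--cycles in $F\times I$, with $b$ in the interior and with projections to $F$ in general position. Define $\lk(a,b)$ to be the sum of the local intersection numbers of the projections at those crossings where $a$ lies above $b$. This number is $C$--invariant, and it depends only on the class of $a$ in the homology of the complement of $b$. If both cycles are in the interior, then
\begin{equation}\label{eq:skew}
\lk(a,b)-\lk(b,a)=[a]\cdot[b],
\end{equation}
where brackets denote classes in $H$. In $\D\times I$, the same definition gives the usual linking number, up to a global sign.

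Call a knot $c$ in the complement of $\sigma_0$ \emph{admissible} if it lifts to a closed curve $\wt c\subset F\times I$. We fix such a lift, so that the preimage of $c$ consists of the $n$ disjoint curves $g\wt c$. Let $c'$ be the parallel copy of $c$ with $\lk(c',c)=1$, and let $\wt c\,'$ be its lift next to $\wt c$. Define
\[
z(c)=[\wt c\,]\in H,\qquad f(c)=\sum_{g\in C}\lk(\wt c\,',g\wt c\,)\,g\in\Z[C].
\]
Each crossing of $c'$ over $c$ lifts to exactly one crossing of $\wt c\,'$ over a translate of $\wt c$. Thus the coefficients of $f(c)$ sum to one.

\begin{lemma}\label{lem:skew}
We have $f(c)-\overline{f(c)}=\langle z(c),z(c)\rangle$.
\end{lemma}

\begin{proof}
An isotopy in a tubular neighborhood exchanges $c$ and $c'$. The coefficient of $g$ in $\overline{f(c)}$ is therefore
\[
\lk(\wt c\,',g^{-1}\wt c\,)=\lk(g\wt c\,',\wt c\,)=\lk(g\wt c,\wt c\,').
\]
Now apply~\eqref{eq:skew}.
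\end{proof}

\begin{lemma}\label{lem:homology}
Suppose that $c$ is admissible and is unknotted in $\D\times I$. Surgery on $c$ with slope $c'$ turns $\sigma_0$ into a string link $\sigma$ with
\[
H_1(N_\sigma)=\frac{H\oplus\Z[C]\,m}{\Z[C]\,\bigl(z(c)+f(c)m\bigr)}.
\]
For $a\in H$, we have $i_0(a)=a$ and $i_1(a)=a+\langle a,z(c)\rangle m$.
\end{lemma}

\begin{proof}
The surgery has coefficient $\pm1$ on an unknot, so it returns $\D\times I$ relative to the boundary. It lifts to a surgery on the curves $g\wt c$ with slopes $g\wt c\,'$, and the result upstairs is $N_\sigma$.

Let $X$ be the complement of the curves $g\wt c$ in $F\times I$. Pushing cycles downward shows that $H_1(X)$ is generated by curves in the bottom surface and by the $n$ meridians. Consider the equivariant map
\[
H_1(X)\to H\oplus\Z[C]\,m,\qquad a\mapsto[a]+\sum_{g\in C}\lk(a,g\wt c\,)\,gm .
\]
It is the identity on the homology of the bottom surface, and it sends the suitably oriented meridians to the basis $\{gm\}$. Hence it is an isomorphism.

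This map sends $\wt c\,'$ to $z(c)+f(c)m$, and the surgery kills the translates of that class. A curve $a$ in the top surface lies above $g\wt c$ at every crossing, so $\lk(a,g\wt c\,)=[a]\cdot gz(c)$. This gives the formula for $i_1$.
\end{proof}

\subsection{Changing crossings}

Let $S\subset\Z[C]$ be the subgroup generated by the elements $g+g^{-1}-2$. Equivalently, $S$ consists of the elements $w+\bar w$ with $w(1)=0$.

\begin{lemma}\label{lem:clasp}
Given an admissible knot $c$ and an element $s\in S$, there is an admissible knot $c_1$ that is unknotted in $\D\times I$ and satisfies $z(c_1)=z(c)$ and $f(c_1)=f(c)+s$.
\end{lemma}

\begin{proof}
Let $\beta$ be an arc from $c$ to itself in the complement of $\sigma_0$. Its lift starting on $\wt c$ ends on $g\wt c$, for some $g=g(\beta)\in C$. Push a finger of $c$ along $\beta$ and through $c$. This crossing change is a homotopy in the complement of $\sigma_0$, so it preserves admissibility and $z(c)$.

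Upstairs, $\wt c$ passes through $g\wt c$, and $g^{-1}\wt c$ passes through $\wt c$. These crossing changes are translates of each other, so they have the same sign. If the parallel copy is carried along, then $f(c)$ changes by $\pm(g+g^{-1})$. Restoring the condition $\lk(c',c)=1$ adds $\mp2$. The net change is
\[
\pm(g+g^{-1}-2),
\]
and a half twist in the finger reverses the sign. In particular, $f(c)$ is unchanged when $g=1$.

Now modify $\beta$ by summing it with meridians of the strands of $\sigma_0$. This does not affect the isotopy class of $c\cup\beta$ in the ball $\D\times I$. The monodromies of the two meridians generate $C$, so $g(\beta)$ can be given any value in this way.

We first perform crossing changes that add $s$ to $f(c)$. We then choose a sequence of crossing changes that unknots the resulting curve in the ball, and we perform each of them along an arc with $g(\beta)=1$.
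\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
Represent $ye\in H$ by a loop in $F$ that misses the preimages of $x_p$ and $x_q$. Project this loop to $\D$, and perturb it to an embedded curve $c\subset\D\times I$. Then $c$ is admissible, with $z(c)=ye$. By Lemma~\ref{lem:skew}, $f(c)-\overline{f(c)}=y\bar y\delta$. Hence $s_0=f-f(c)$ satisfies $\bar s_0=s_0$.

Write $\Delta=a_0+\sum_{j>0}a_j(t^j+t^{-j})$. Since $\Delta(1)=1$, we have $1-\Delta=w+\bar w$, where $w=\sum_{j>0}a_j(1-t^j)$. Therefore
\[
s=s_0(1-\Delta)=s_0w+\overline{s_0w}
\]
lies in $S$. Lemma~\ref{lem:clasp} gives an unknotted admissible curve $c_1$ with $z(c_1)=ye$ and $f(c_1)\equiv f$ modulo $\Delta$. Apply Lemma~\ref{lem:homology} to $c_1$, tensor with $R$, and use $\langle ve,ye\rangle=v\bar y\delta$.
\end{proof}

\section{Classifying the metabolizers of slice disks}\label{sec:met}

\subsection{Every metabolizer is realized}

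\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
By Lemma~\ref{lem:graphs}, we must realize $P_\gamma$ for a given $\gamma\in R_\Q$ with $\gamma\bar\gamma=1$. Define $\epsilon,\xi\in R_\Q\subset\Q[C]$ one field at a time. On a field where $\gamma\neq1$, put
\[
\epsilon=1,\qquad\xi=\frac{\delta}{1-\gamma}.
\]
On the remaining fields, put $\epsilon=\xi=0$. From $\bar\delta=-\delta$ and $\bar\gamma=\gamma^{-1}$, we obtain
\[
\bar\xi=\gamma\xi,\qquad \xi-\bar\xi=\epsilon\delta .
\]
Choose an integer $b>0$ such that $b\epsilon$ and $b\xi$ lie in $\Z[C]$, and set $y=b\epsilon$ and $f=b^2\xi$. Then $f-\bar f=y\bar y\delta$. Let $\sigma$ be the string link given by Proposition~\ref{prop:real}.

The ring $\Q[C]$ is semisimple, and $A(Q;\Q)$ is a module over its factor $R_\Q$. We may therefore compute $P(D_\sigma)$ after tensoring with each field in $R_\Q$.

On a field where $\gamma=1$, we have $y=f=0$. The map is $(u,v)\mapsto(u-v)e$, and its kernel is $\{u=v\}$.

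On a field where $\gamma\neq1$, the relation reads $e=-b\xi m$, so the target is free on $m$. Since $\xi-\delta=\gamma\xi$, the map is
\[
(u,v)\mapsto-b\bigl(\xi u-(\xi-\delta)v\bigr)m=-b\xi\,(u-\gamma v)\,m .
\]
By Lemma~\ref{lem:delta}, $\xi\neq0$, so the kernel is $\{u=\gamma v\}$.

Thus $P(D_\sigma)=P_\gamma$. By Theorem~\ref{thm:std}, the disk $D_\sigma$ lies in the standard 4--ball.
\end{proof}

\subsection{A congruence for homotopy-ribbon disks}

Let $V=(\Z/q)[t]/(t^p-1)$. We think of an element of $V$ as a necklace with $p$ beads and $q$ colors.

\begin{proposition}\label{prop:cong}
Let $D$ be a homotopy-ribbon disk for $Q$ in a homotopy 4--ball. There is an integer $k$ such that whenever $u,v\in\Lambda$ represent an element $(u,v)$ of $P(D)$, we have
\[
(t-1)(u-t^kv)=0\quad\text{in }V .
\]
\end{proposition}

\begin{proof}
Let $C_q=\langle t^p\rangle$ be the subgroup of $C$ of order $q$. The quotient $F'=F/C_q$ is the $p$--fold cover of $\D$ branched only at $x_p$, so it is a disk. The map $F\to F'$ is branched at the $p$ points $w_j=t^jw_0$ that lie over $x_q$, where $j\in\Z/p$.

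For a loop $a\subset F$ that misses the fixed points of $C_q$, let $n_j$ be the winding number of its image about $w_j$, and put
\[
\psi(a)=\sum_jn_jt^j\in V.
\]
A small loop around a fixed point winds $q$ times, so $\psi$ defines a $\Lambda$--homomorphism $H\to V$. The monodromy of $F\to F'$ is the same around every $w_j$. Hence a loop in $F'$ that winds once about $w_1$, minus once about $w_0$, and zero times about the other points lifts to a closed loop. It follows that $t-1$ lies in $\psi(H)=\Lambda\psi(e)$.

By Theorems~\ref{thm:CG} and~\ref{thm:MZ}, $P(D)$ is the kernel of $H_1(\wh F;\Q)\to H_1(N_\sigma;\Q)$ for some rational $\sigma$. The quotient $N'=N_\sigma/C_q$ is the $p$--fold cover of a ball branched along the unknotted arc $\sigma_p$, so it is a ball.

The strand $\sigma_q$ lifts to $p$ disjoint arcs $\alpha_j=t^j\alpha_0$ in $N'$, where $\alpha_j$ begins at the point $w_j$ of the bottom disk. By equivariance, there is an integer $k$ such that $\alpha_j$ ends at the point $w_{j-k}$ of the top disk, for every $j$. The first homology of the complement of these arcs is freely generated by their meridians. Send the meridian of $\alpha_j$ to $t^j\in V$. As before, this defines a homomorphism $\Psi\colon H_1(N_\sigma)\to V$, and
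\[
\Psi\circ i_0=\psi,\qquad\Psi\circ i_1=t^k\psi .
\]

Now suppose that $(u,v)\in P(D)$. Since $N_\sigma$ is a handlebody, $H_1(N_\sigma)$ is torsion-free, so $i_0(ue)=i_1(ve)$ holds integrally. Applying $\Psi$ gives $(u-t^kv)\psi(e)=0$. As $t-1$ is a multiple of $\psi(e)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Define
\[
h=\begin{cases}1+2t&\text{if }q\geq3,\\ 1+t+t^3&\text{if }q=2\text{ and }p\geq7.\end{cases}
\]
We claim that $h\neq t^k\bar h$ in $V$ for every $k$. In other words, no reflection $j\mapsto k-j$ of $\Z/p$ preserves the coefficients of $h$.

In the first case, such a reflection would fix both $0$ and $1$, which forces $p\mid2$. In the second case, $p$ is odd, so the reflection has exactly one fixed point. It would then fix one element of $\{0,1,3\}$ and exchange the other two. The three possibilities force $p\mid4$, $p\mid1$, and $p\mid5$. This proves the claim.

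For an integer $j\geq1$, put $h_j=h+qj$. This polynomial has no zeros on the unit circle, so it is a unit of $R_\Q$. Let $\gamma_j=h_j/\bar h_j$. Then $\gamma_j\bar\gamma_j=1$ and $(h_j,\bar h_j)\in P_{\gamma_j}$.

Suppose that $P_{\gamma_j}$ is the metabolizer of a homotopy-ribbon disk. Since $h_j=h$ in $V$, Proposition~\ref{prop:cong} gives $(t-1)(h-t^k\bar h)=0$ in $V$ for some $k$. Thus all $p$ coefficients of $h-t^k\bar h$ are equal. Their sum is $h(1)-h(1)=0$, and $p$ is invertible modulo $q$, so they all vanish. This contradicts the claim.

Finally, suppose that $\gamma_i=\gamma_j$ with $i\neq j$. Then $q(j-i)(h-\bar h)=0$ in $R_\Q$, so $\gamma_j=1$. But $P_1$ is the metabolizer of the product disk, which is ribbon. Hence the metabolizers $P_{\gamma_j}$ are pairwise distinct.
\end{proof}

\begin{remark}
The smallest examples are $Q_{4,3}$ and $Q_{7,2}$. Every two-colored necklace with three or five beads has a reflection symmetry, so this argument says nothing about $Q_{3,2}$ and $Q_{5,2}$. The next section applies to those two knots as well.
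\end{remark}

\section{Colorings and local maxima}\label{sec:color}

Choose a prime $\ell\equiv1\pmod n$ and an element $\omega\in\F_\ell$ of order $n$. Then $\omega$ and $\omega^{-1}$ are distinct roots of $\Delta$. For the square knot, we may take $\ell=7$ and $\omega=3$. Given a $\Lambda$--module $X$ and $\alpha\in\F_\ell^*$, write
\[
X_\alpha=X\otimes_\Lambda\F_\ell,\qquad\text{where $t$ acts on $\F_\ell$ as $\alpha$.}
\]

Let $J=\#^rQ$, so that $A(J)=R^{2r}$ and $A(J)_\omega=\F_\ell^{2r}$. A choice of meridian identifies the maximal metabelian quotient of $\pi_1(E_J)$ with $A(J)\rtimes\Z$. Our coloring is the composition
\[
\rho\colon\pi_1(E_J)\longrightarrow A(J)\rtimes\Z\longrightarrow\F_\ell^{2r}\rtimes_\omega\Z/n .
\]

\begin{lemma}\label{lem:extend}
The coloring $\rho$ extends over a smooth slice disk for $J$ in $B^4$.
\end{lemma}

\begin{proof}
Choose $y\in\Z[C]$ with $y(\omega)=0$ and $y(\omega^{-1})\neq0$ in $\F_\ell$. Since $\bar\delta=-\delta$, we can write $\delta=\delta_0-\bar\delta_0$ with $\delta_0\in\Z[C]$. Put $f_0=y\bar y\delta_0$. Then
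\[
f_0-\bar f_0=y\bar y\delta,\qquad f_0(\omega)=0.
\]
Let $\sigma$ be the string link given by Proposition~\ref{prop:real} for $y$ and $f_0$.

The relation $ye+f_0m$ vanishes at $\omega$, so $A(D_\sigma)_\omega$ has basis $e,m$. The map from $A(Q)_\omega$ is
\[
(u,v)\mapsto(u-v)\,e-v\,y(\omega^{-1})\,\delta(\omega)\,m,
\]
which is an isomorphism by Lemma~\ref{lem:delta}.

Let $D$ be the boundary connected sum of $r$ copies of $D_\sigma$. Alexander modules are additive under this operation, so $A(J)_\omega\to A(D)_\omega$ is an isomorphism. Using the same meridian as before, the composition
\[
\pi_1(E_D)\longrightarrow A(D)\rtimes\Z\longrightarrow A(D)_\omega\rtimes\Z/n
\]
is then an extension of $\rho$.
\end{proof}

\begin{lemma}\label{lem:coker}
Let $D$ be any slice disk for $J$ in a homotopy 4--ball. If $\rho$ extends over $D$, then the cokernel of $A(J)\to A(D)$ cannot be generated by fewer than $r$ elements over $\Lambda$.
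\end{lemma}

\begin{proof}
We show that the map $A(J)_{\omega^{-1}}\to A(D)_{\omega^{-1}}$ is zero and that its target has dimension at least $r$.

The polynomial $t^n-1$ has $n$ distinct roots in $\F_\ell$, so $A(J;\F_\ell)$ is the sum of its eigenspaces $L_\alpha$. Each $L_\alpha$ projects isomorphically onto $A(J)_\alpha$, and $L_\alpha$ is orthogonal to $L_\beta$ unless $\alpha\beta=1$.

Restricting an extension of $\rho$ to the commutator subgroup gives a $\Lambda$--homomorphism $A(D)\to A(J)_\omega$. Its composition with $A(J)\to A(D)$ is the natural projection. Hence $P(D;\F_\ell)\cap L_\omega=0$. Being $t$--invariant, $P(D;\F_\ell)$ is the sum of its intersections with the eigenspaces, so it is orthogonal to $L_{\omega^{-1}}$. By Lemma~\ref{lem:half}, it contains $L_{\omega^{-1}}$. This proves that the map is zero.

Now work over $\Q$, and let $\Phi_n$ be the $n$th cyclotomic polynomial. The $\Phi_n$--primary summand of $A(J;\Q)$ is $(\Q[t]/\Phi_n)^{2r}$, and the form on it is nonsingular. By Lemma~\ref{lem:half}, exactly half of this summand dies in $A(D;\Q)$. Thus $A(D;\Q)$ has a submodule isomorphic to $(\Q[t]/\Phi_n)^r$. It is a finitely generated torsion module over the principal ideal domain $\Q[t^{\pm1}]$, so it has at least $r$ cyclic $\Phi_n$--primary summands.

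It follows that $A(D)/\Phi_nA(D)$ has rank at least $r$ over the domain $\Lambda/(\Phi_n)$. The maximal ideal $(\ell,t-\omega^{-1})$ contains $\Phi_n$, so Nakayama's Lemma gives $\dim A(D)_{\omega^{-1}}\geq r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Part (1) is Lemma~\ref{lem:extend}.

For part (2), suppose that $D\subset B^4$ has $\mu$ local maxima. Then $E_D$ has a handle decomposition relative to $E_J$ with no 0--handles and with $\mu$ 1--handles~\cite[Section~6.2]{GS99}. The cokernel of $A(J)\to A(D)$ is the relative first homology of the infinite cyclic covers, so it is generated by $\mu$ elements. If $\rho$ extends over $D$, then $\mu\geq r$ by Lemma~\ref{lem:coker}.

For part (3), note that $A(J)\to A(D)$ is onto when $D$ is homotopy-ribbon, and apply Lemma~\ref{lem:coker} again.
\end{proof}

\end{document}
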